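# Absence of level repulsion in mixed-type convex billiards

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the short range spectral statistics of the odd states of the billiards $w=z+\lambda z^2$, $0<\lambda<1/4$. Microwave measurements at $\lambda=0.15$ gave a Brody-like spacing distribution, whereas the Berry–Robnik picture predicts that level repulsion disappears in the semiclassical limit. We prove that it does. For every shape in the family, a fraction at least $cS$ of the consecutive spacings near the $N$-th level are at most $S$, after averaging over a parameter interval of length only $N^{-1+o(1)}$. The bound holds down to $S=N^{-M}$ for any $M$. For almost every individual shape a bound of the same form holds in logarithmic average over the spectrum, so the limiting distribution cannot be a Brody law with positive exponent. No assumption is made about the chaotic states.

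## 1. Introduction

The distribution of spacings between consecutive energy levels is the most common quantum indicator of the type of classical motion. It is expected to be Poissonian for integrable systems [1] and to follow random matrix theory for chaotic ones [2]. For systems of mixed type, Berry and Robnik [3] proposed that the regular and chaotic regions contribute independent level sequences, so that the spacing density stays positive at zero. The empirical Brody distribution [4] instead vanishes there as a fractional power.

Veble, Kuhl, Robnik, Stöckmann, Liu and Barth [5] tested these alternatives with a microwave resonator shaped as the $\lambda=0.15$ member of Robnik's family [6]. The first 180 odd levels followed the Brody law better than the Berry–Robnik law. The authors attributed this to the low energy and expected the Berry–Robnik picture to take over in the semiclassical limit.

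Numerical work on mixed systems supports that expectation [7–9], and so do random matrix models of dynamical tunneling [10, 11]. In particular, Bäcker *et al.* [11] predict a repulsion exponent that decreases with the effective Planck constant. These arguments are not proofs.

The rigorous results are of a different kind. For flat tori and boxes there are theorems counting close pairs of levels [12–15]. For convex billiards, Lazutkin constructed a positive density of whispering gallery quasimodes [16, 17]. Shnirelman [18] found the near-degeneracies between the two senses of rotation, but these are removed by keeping one parity, as was done in [5]. Boulard [19] showed that a generic planar domain has arbitrarily small gaps, which does not determine their frequency. To our knowledge, the absence of level repulsion has not been proved for any smooth desymmetrized billiard of mixed type.

In this work we prove it for Robnik's family. Theorem 1 applies to every $\lambda\in(0,1/4)$, including $0.15$, with an average over a vanishingly small range of shapes. Theorem 2 removes that average for almost every $\lambda$. Both concern consecutive spacings of the complete odd spectrum, and both extend to other families of symmetric convex billiards under one explicit geometric condition.

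The proof follows the whispering gallery levels as the shape changes. Levels on different caustics move with different velocities, so whole packs of them overtake one another. Using level velocities in this way goes back to Hassell [20], and Gomes and Hassell [21] used the transversal crossing of KAM quasi-levels to study scarring. A count of crossings or of close pairs is not enough here, because a few large clusters could account for all of them. The additional ingredient is an elementary inequality that converts overtaking into a lower bound on consecutive spacings, whatever the clustering.

Section 2 contains the definitions and the two theorems that we quote. In section 3 we construct the moving levels and prove the overtaking inequality. The results are stated and proved in section 4.

## 2. Theory and Definitions

Let $\Omega_\lambda$ be a $C^\infty$ family of bounded planar domains, with $\lambda$ in an open interval. The boundaries are $C^\infty$, have positive curvature $\kappa$, and are symmetric under $y\to-y$. The main example is the image of the unit disc under

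$$w=z+\lambda z^2,\qquad 0<\lambda<1/4. \tag{2.1}$$

Let $E_1(\lambda)\le E_2(\lambda)\le\dots$ be the Dirichlet eigenvalues $E=k^2$ of $-\Delta$ on functions odd in $y$. Weyl's law gives $E_n\sim8\pi n/|\Omega_\lambda|$. The min–max principle, applied after pulling back to a fixed domain, gives locally uniformly in the parameter

$$|E_n(\lambda)-E_n(\lambda')|\le Cn|\lambda-\lambda'|. \tag{2.2}$$

The unfolded spacings and their cumulative distribution near the $N$-th level are

$$S_n=\frac{|\Omega_\lambda|}{8\pi}(E_{n+1}-E_n),\qquad W_N(\lambda,S)=\frac1N\#\{N\le n<2N:\ S_n\le S\}. \tag{2.3}$$

Including the perimeter term in the unfolding would change $S_n$ only by a factor $1+o(1)$.

As $S\to0$, the two competing laws behave as

$$W_{\rm BR}(S)\sim(1-\rho_2^2)S,\qquad W_{\rm Brody}(S)\sim{\rm const}\cdot S^{1+\beta}. \tag{2.4}$$

Here $\rho_2<1$ is the relative measure of the chaotic component, and $\beta=1$ is the Wigner case. By level repulsion we mean $W(S)=o(S)$.

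Write $L$ for the perimeter and $G=\oint\kappa^{2/3}ds$. We call $\lambda_0$ *nondegenerate* if

$$\frac{d}{d\lambda}\,\frac{G^3}{L}\ne0\quad\text{at }\lambda=\lambda_0. \tag{2.5}$$

Every member of the family (2.1) is nondegenerate, as we show in subsection 4.3.

The first quoted result is Lazutkin's theorem [16], in the smooth form due to Pöschel [22] and to Kovachev and Popov [23].

**(K)** *Let $\mathbf x(s)$ be the counterclockwise arclength parametrization of a closed convex $C^\infty$ curve of positive curvature. There are $\omega_0>0$, a set $\Theta\subset(0,\omega_0)$ and a $C^\infty$ function $s(\zeta,\omega)$ on $\mathbb R\times[0,\omega_0]$, with $\partial_\zeta s>0$ and $s(\zeta+1,\omega)=s(\zeta,\omega)+L$, such that:*

- *for $\omega\in\Theta$ and every $\zeta$, the points $\mathbf x(s(\zeta+j\omega,\omega))$, $j\in\mathbb Z$, are the successive bounces of a billiard trajectory;*
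- *$\kappa^{2/3}\partial_\zeta s=G$ at $\omega=0$;*
- *$\Theta$ has positive measure in every neighbourhood of $0$.*

The second is Huang's weighted count of rational points near a surface [24]. His local statement gives the following by a partition of unity. Here $\|\cdot\|$ is the distance to the nearest integer.

**(H)** *Let $f$ be $C^\infty$ on an open subset of $\mathbb R^2$, with $\det\nabla^2f\ne0$. Let $w\ge0$ be $C^\infty$ and compactly supported in that set. For $0<\varepsilon<1/2$,*

$$\sum_{\substack{\mathbf a\in\mathbb Z^2,\ 1\le m\le Q\\ \|mf(\mathbf a/m)\|<\varepsilon}}w(\mathbf a/m)=\frac23\,\varepsilon Q^3\int w+O\!\left(Q^2e^{C\sqrt{\ln Q}}\right), \tag{2.6}$$

*with constants depending only on $f$ and $w$.*

## 3. Analytical technique

Throughout this section $\lambda_0$ is a fixed nondegenerate parameter, and (K) is applied to $\Omega_{\lambda_0}$ only. We parametrize the nearby boundaries smoothly by $L$-periodic functions $\mathbf x_\lambda(s)$. We choose them so that $\mathbf x_{\lambda_0}=\mathbf x$ and so that $s\to-s$ corresponds to the reflection.

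### 3.1. Invariant curves and their velocities

Let $\langle\cdot\rangle$ denote the mean over $0\le\zeta\le1$. Define the mean chord

$$B(\omega,\lambda)=\big\langle\,|\mathbf x_\lambda(s(\zeta+\omega,\omega))-\mathbf x_\lambda(s(\zeta,\omega))|\,\big\rangle,$$

and put

$$B(\omega)=B(\omega,\lambda_0),\qquad F(\omega)=\partial_\lambda B(\omega,\lambda_0),\qquad v=-\frac FB,\qquad r=\frac{B}{B'}-\omega. \tag{3.1}$$

For $\omega\in\Theta$, let $\theta(s)$ be the angle between the outgoing chord and the tangent, and let $\mathbf n$ be the outward normal. By the reflection law, displacing the boundary points by $\mathbf Y(s)$ changes the mean chord to first order by $\langle2\sin\theta\,\mathbf Y\cdot\mathbf n\rangle$. Taking $\mathbf Y=\mathbf x$ and $\mathbf Y=\partial_\lambda\mathbf x_\lambda$ gives the first two of the identities

$$B=\langle2\sin\theta\,\mathbf x\cdot\mathbf n\rangle,\qquad F=\langle2\sin\theta\,\partial_\lambda\mathbf x_\lambda\cdot\mathbf n\rangle,\qquad B'=\oint\cos\theta\,ds. \tag{3.2}$$

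For the third, note that varying the second argument of $s$ is a tangential displacement and contributes nothing. Only the shift $\zeta+\omega$ has to be differentiated.

**Lemma 1.** *There is a compact interval $U\subset(0,\omega_0)$ on which $B>0$, $B'>0$, $B''<0$ and $v'\ne0$. It contains a compact set $\Theta_0\subset\Theta$ of positive measure such that, for some $\gamma>0$ and all $\omega\in\Theta_0$, we have $\theta<\pi/2$ and $\|j\omega\|\ge\gamma j^{-2}$ for $j\ge1$.*

*Proof.* A short arc of length $l$ has chord $l-\kappa^2l^3/24+O(l^4)$, and the mean length of our arcs is exactly $\omega L_\lambda$. We therefore have the familiar expansion (compare [25])

$$B(\omega,\lambda)=L_\lambda\omega-\frac{\omega^3}{24}Q(\omega,\lambda),\qquad Q(0,\lambda)=\langle\kappa_\lambda^2|\partial_\zeta\mathbf x_\lambda|^3\rangle,$$

with $Q$ smooth. Jensen's inequality gives $Q(0,\lambda)\ge G_\lambda^3$, and by (K) equality holds at $\lambda_0$. The two sides thus have the same derivative there. It follows that

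$$B'=L+O(\omega^2),\qquad B''=-\frac{G^3\omega}{4}+O(\omega^2),\qquad v'=\frac{\omega}{12}\frac{d}{d\lambda}\frac{G^3}{L}+O(\omega^2).$$

Also $\theta=O(\omega)$. All the inequalities on $B$, $v$ and $\theta$ hold for small $\omega>0$. Since almost every number satisfies the Diophantine condition for some $\gamma$, the last part of (K) provides $U$ and $\Theta_0$. ∎

In particular $r'=-BB''/B'^2>0$ on $U$.

### 3.2. Quasi-levels

The next statement is a version of the Keller–Rubinow quantization [26] and of Lazutkin's construction [17]. Quasimodes depending on a parameter were constructed in much greater generality by Popov and Topalov [27]. We give a direct proof of the form needed here, using superpositions of plane waves as in the scattering approach [28].

**Proposition 2.** *Fix $M$. For $\omega\in\Theta_0$ and a large integer $m$, put $k_0=2\pi m/B'(\omega)$, and let $q$ be an integer nearest to $mr(\omega)+1/4$. There is a real $C^1$ function $k(\lambda)=k_0+O(1)$ on $|\lambda-\lambda_0|\le1/k_0$ such that*

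$$\min_n\big|k(\lambda)-\sqrt{E_n(\lambda)}\big|\le C_Mk_0^{-M}, \tag{3.3}$$

$$k(\lambda_0)=\frac{2\pi(q-\frac14+m\omega)}{B(\omega)}+O(k_0^{-1}),\qquad \frac{d\ln k}{d\lambda}=v(\omega)+O(k_0^{-1}). \tag{3.4}$$

*All constants are uniform in $\omega$ and $m$. Those implied by the $O$ symbols are independent of $M$ once $m\ge m_0(M)$.*

*Proof.* Put $h=1/k_0$ and $\tau=k_0(\lambda-\lambda_0)$, so that $|\tau|\le1$. Within this proof, $O(h^j)$ means that the bound also holds for every derivative in $\tau$ and in the boundary or angle variables.

*Rays.* Let $\mathbf e(\varphi)=(\cos\varphi,\sin\varphi)$, and let $\varphi_0(s)$ be the direction of the tangent. The outgoing and incoming chords at $s$ have directions $\varphi_\pm=\varphi_0\pm\theta$. If $\hat s$ is the next bounce and $\ell$ the chord length, then

$$\mathbf x(\hat s)=\mathbf x(s)+\ell\,\mathbf e(\varphi_+(s)),\qquad \varphi_-(\hat s)=\varphi_+(s).$$

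Differentiating the first relation and projecting on $\mathbf e'(\varphi_+)$ gives

$$\ell\varphi_+'=\sin\theta(s)+\hat s'\sin\theta(\hat s)>0.$$

Thus $\varphi_\pm$ are diffeomorphisms of the circle, and exactly one chord of the family has a given direction $\varphi$. Write its line as $\mathbf r\cdot\mathbf e'(\varphi)=\Psi'(\varphi)$, and set

$$\Phi(s,\varphi)=\mathbf x(s)\cdot\mathbf e(\varphi)-\Psi(\varphi).$$

A line meets the boundary at most twice, so the only stationary points in $\varphi$ are $\varphi_\pm(s)$. Differentiating $\Phi_\varphi(s,\varphi_\pm(s))=0$ gives

$$\Phi_{\varphi\varphi}(s,\varphi_\pm)=\pm\frac{\sin\theta}{\varphi_\pm'}.$$

The critical values $\Sigma_\pm(s)$ both have derivative $\cos\theta$. By (3.2), $\Psi(\varphi+2\pi)-\Psi(\varphi)=-B'$, so $e^{-ik_0\Psi}$ is periodic. Moreover $\Sigma_--\Sigma_+$ is constant. Averaging the identity $\Sigma_-(\hat s)=\Sigma_+(s)+\ell$ over $\zeta$ shows that this constant is $B-\omega B'$. Hence $k_0(\Sigma_--\Sigma_+)=2\pi mr$.

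*Plane waves.* For a periodic amplitude $a(\varphi,\tau)$ and a bounded complex function $\xi(\tau)$, put $k=k_0+\xi$ and

$$u(\mathbf r)=\Big(\frac{k_0}{2\pi}\Big)^{1/2}\int_0^{2\pi}a\,e^{ik\,\mathbf r\cdot\mathbf e(\varphi)-ik_0\Psi(\varphi)}\,d\varphi. \tag{3.5}$$

This solves $(\Delta+k^2)u=0$ exactly. We will take $a=a_0+O(h)$ and $\xi=\xi_0+O(h)$. Then $k\mathbf x_\lambda=k_0\mathbf x+\mathbf Y$, where

$$\mathbf Y=\mathbf Y_0+O(h),\qquad \mathbf Y_0=\xi_0\mathbf x+\tau\,\partial_\lambda\mathbf x_\lambda|_{\lambda_0}.$$

Stationary phase with parameters [29, §7.7] gives the boundary residual

$$\mathcal R:=e^{-ik_0\Sigma_+}u(\mathbf x_\lambda(s))=A_++A_-+O(h), \tag{3.6}$$

where

$$A_+=a_0(\varphi_+)e^{i\mathbf Y_0\cdot\mathbf e(\varphi_+)}\Big(\frac{\varphi_+'}{\sin\theta}\Big)^{1/2}e^{i\pi/4},$$

$$A_-=a_0(\varphi_-)e^{i\mathbf Y_0\cdot\mathbf e(\varphi_-)}\Big(\frac{\varphi_-'}{\sin\theta}\Big)^{1/2}e^{2\pi imr-i\pi/4}.$$

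*Leading order.* Regard $\varphi_\pm$ as functions of $\zeta$, so that $\varphi_+(\zeta)=\varphi_-(\zeta+\omega)$. Take

$$a_0(\varphi_-(\zeta))=(d\varphi_-/d\zeta)^{-1/2}e^{i\phi(\zeta)},$$

with $\phi$ real and periodic. Since $\mathbf e(\varphi_-)-\mathbf e(\varphi_+)=2\sin\theta\,\mathbf n$, we have $A_-=-A_+$ provided that

$$\phi(\zeta+\omega)-\phi(\zeta)=2\sin\theta\,\mathbf Y_0\cdot\mathbf n+2\pi\big(mr-q+\tfrac14\big). \tag{3.7}$$

By (3.2), the right side has mean zero when

$$\xi_0=\frac{2\pi(q-\frac14-mr)-\tau F}{B}. \tag{3.8}$$

This is bounded by the choice of $q$. The Diophantine condition allows us to solve (3.7) by Fourier series, with uniform bounds on every derivative. Now $\mathcal R=O(h)$, and $|A_+|=(\partial_\zeta s\,\sin\theta)^{-1/2}$ is bounded away from zero.

*Higher orders.* Suppose $\mathcal R=h^j\mathcal R_j$ with $j\ge1$ and $\mathcal R_j=O(1)$. Add $h^ja_0b$ to $a$ and $h^j\xi_j$ to $\xi$, where $b,\xi_j=O(1)$. Stationary phase shows that the residual changes by

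$$h^jA_+\big[b(\varphi_+)-b(\varphi_-)-2i\xi_j\sin\theta\,\mathbf x\cdot\mathbf n\big]+O(h^{j+1}).$$

We set the bracket equal to $-\mathcal R_j/A_+$. Taking the mean determines $\xi_j$, because $\langle2\sin\theta\,\mathbf x\cdot\mathbf n\rangle=B\ne0$. What remains is an equation of the form (3.7) for $b$. By induction we obtain $\mathcal R=O(h^j)$ for any prescribed $j$. The first correction does not depend on $j$, so (3.4) follows from (3.8) for the real part of $k$.

*Passage to the spectrum.* Stationary phase also gives

$$\partial_nu=-2ik_0e^{ik_0\Sigma_+}\big(A_+\sin\theta+O(h)\big)$$

on the boundary. Put $u_{\rm o}(x,y)=u(x,y)-u(x,-y)$. The relative phase of the two terms in $\partial_nu_{\rm o}$ has derivative $k_0(\cos\theta(s)+\cos\theta(-s))\ge ck_0$. Integration by parts shows that they are asymptotically orthogonal, so $\|\partial_nu_{\rm o}\|_{L^2(\partial\Omega_\lambda)}\ge ck_0$.

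The boundary values of $u_{\rm o}$ have $C^2$ norm at most $Ch^{j-2}$. Subtracting an odd extension of them gives an odd function $\psi\in H^2\cap H_0^1$ with

$$\|(\Delta+k^2)\psi\|\le Ch^{j-4}.$$

For $j\ge5$, the trace theorem and elliptic regularity give

$$ck_0\le\|\partial_n\psi\|_{L^2(\partial\Omega_\lambda)}\le C\|\Delta\psi\|\le Ck_0^2\|\psi\|+Ch^{j-4},$$

so $\|\psi\|\ge ch$. By the spectral theorem, $k^2$ is within $Ch^{j-5}$ of an odd eigenvalue. Taking $j$ large and replacing $k$ by its real part proves (3.3). ∎

We call the functions $k(\lambda)$ *quasi-levels*.

### 3.3. Overtaking and small spacings

Fix $\sigma>0$. In a finite collection of real numbers, counted with multiplicity, call a point $y$ *crowded* if for some integer $l\ge1$ the interval $[y-l\sigma,y)$ contains at least $l$ points. The first lemma is the usual covering argument behind the one-sided maximal inequality.

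**Lemma 3.** *The number of crowded points is at most twice the number of consecutive gaps of length at most $2\sigma$.*

*Proof.* Order the points as $y_1\le y_2\le\dots$. If $y_p$ is crowded, then $y_p-y_{p-l}\le l\sigma$ for some $l\ge1$. At least half of the $l$ gaps $y_i-y_{i-1}$ with $p-l<i\le p$ are then at most $2\sigma$.

Take this block of indices for the largest crowded $p$. Repeat with the largest crowded index not exceeding $p-l$, and continue. The blocks are disjoint and cover all crowded indices. ∎

**Lemma 4.** *Let $y,y_1,\dots,y_n$ be members of a collection depending on $\lambda$ in an interval, and let every $y-y_i$ be Lipschitz with constant $V$. Suppose that $y\le y_i$ for all $i$ at one end of the interval, and $y\ge y_i+n\sigma$ for all $i$ at the other end. Then $y$ is crowded on a set of parameters of measure at least $n\sigma/V$.*

*Proof.* Relabel the $y_i$ in increasing order at each $\lambda$. This preserves the Lipschitz bounds. Define a smoothed count of the points that $y$ has passed,

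$$\Gamma=\min_{0\le j\le n}\Gamma_j,\qquad \Gamma_j=j+\frac{(y-y_{j+1})_+}{\sigma}\quad(j<n),\qquad \Gamma_n=n. \tag{3.9}$$

The function $\Gamma$ is Lipschitz with constant $V/\sigma$. It equals $0$ at one end of the interval and $n$ at the other.

At almost every $\lambda$, all these functions are differentiable, and $\Gamma'=\Gamma_j'$ for every $j$ that attains the minimum. Let $p$ be the number of $y_i$ strictly below $y$. Then $\Gamma_p=p$, which is the least possible value of $\Gamma_p$, so $\Gamma_p'=0$.

If $\Gamma'\ne0$, then $p$ does not attain the minimum, so $\Gamma_j<p$ for some $j<p$. This says that $y-y_{j+1}<(p-j)\sigma$. The $p-j$ points $y_{j+1},\dots,y_p$ therefore make $y$ crowded.

Thus $\Gamma'$ vanishes almost everywhere outside the set where $y$ is crowded. Integrating $|\Gamma'|\le V/\sigma$ over that set proves the claim. ∎

## 4. Results

### 4.1. Spectra near a given shape

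**Theorem 1.** *Let $\lambda_0$ be nondegenerate. There is $c(\lambda_0)>0$ with the following property. For every $M>0$, all sufficiently large $N$, and every interval $I\ni\lambda_0$ with*

$$N^{-1}e^{(\ln N)^{2/3}}\le|I|\le N^{-3/4}, \tag{4.1}$$

*we have*

$$\frac1{|I|}\int_IW_N(\lambda,S)\,d\lambda\ \ge\ c(\lambda_0)\,S\qquad\text{for all }N^{-M}\le S\le1. \tag{4.2}$$

The shortest interval in (4.1) has length $N^{-1+o(1)}$. By (2.2), the spacings change by $o(1)$ over an interval of length $o(1/N)$. For fixed $S$, improving the exponent $-1$ would therefore amount to proving the bound for the single billiard $\lambda_0$.

*Proof.* Write $\delta=|I|$. The interval contains one of $[\lambda_0,\lambda_0+\delta/2]$ and $[\lambda_0-\delta/2,\lambda_0]$. Reversing the parameter if necessary, we assume it contains the first. Put $k_N=(8\pi N/|\Omega_{\lambda_0}|)^{1/2}$. We describe levels and quasi-levels by the coordinate $y=N\ln k$.

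*Step 1: choice of quasi-levels.* Let $D$ and $\nu$ be large integers, to be fixed below. Around $\nu$ Lebesgue density points of $\Theta_0$ in the interior of $U$, choose disjoint closed intervals $U_1,\dots,U_\nu$ of a common small length $u$, with $|\Theta_0\cap U_i|\ge u/2$. Number them so that $v$ decreases with $i$. There is then $d>0$ such that $v(\omega)-v(\omega')\ge d$ whenever $\omega\in U_i$, $\omega'\in U_{i'}$ and $i<i'$.

In each $\Theta_0\cap U_i$ choose a maximal set of points with mutual distances at least $D/\sqrt N$. It has at least $u\sqrt N/(4D)$ elements. Let $\mathcal F_i$ consist of the quasi-levels with these $\omega$, with $m$ a multiple of $D$, and with $1.1k_N\le k_0\le1.3k_N$. Let $\mathcal F$ be the union of the $\mathcal F_i$.

By (3.4), each member of $\mathcal F$ satisfies

$$\frac{dy}{d\lambda}=Nv(\omega)+O(\sqrt N). \tag{4.3}$$

Since $v'\ne0$ and $r'>0$ on $U$, we can fix $D$, independently of $\nu$, $u$ and $M$, so that the following hold for large $N$:

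- (a) Members with different $\omega$ have velocities $dy/d\lambda$ differing by at least $\sqrt N$ throughout $I$.
- (b) Distinct members with the same $\omega$ have wavenumbers differing by at least $1$ throughout $I$.
- (c) Distinct members have distinct quantum numbers $(m,q)$.

We then have

$$\#\mathcal F_i\ge c_1uN,\qquad \#\mathcal F\le CN, \tag{4.4}$$

with $c_1$ independent of $\nu$ and $u$. We may assume $c_1u\le1$.

*Step 2: the quasi-levels are spread out.* Put

$$T=\frac{Nd\,\delta}{4(\nu+1)}.$$

Divide the $y$ axis into boxes $[jT,(j+1)T)$. Let $n_i(j)$ be the number of members of $\mathcal F_i$ in box $j$ at $\lambda=\lambda_0$. We claim that, for large $N$,

$$\sum_jn_i(j)^2\le C_1u^2TN, \tag{4.5}$$

with $C_1$ independent of $\nu$ and $u$.

Define a smooth function $g$ by $g(4r(\omega))=2\pi/B'(\omega)$ for $\omega\in U$. Differentiation gives $g'(4r)=\pi/(2B)$, so $g'>0$ and $g''\ne0$. Put

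$$K(x_1,x_2)=x_1\,g(x_2/x_1),\qquad p=4q-1.$$

If $4r(\omega_*)=p/m$, then $\omega_*-\omega=O(1/m)$, and

$$q-\tfrac14+m\omega=m\,\frac{B(\omega_*)+(\omega-\omega_*)B'(\omega_*)}{B'(\omega_*)}=m\,\frac{B(\omega)}{B'(\omega_*)}+O(1/m).$$

So (3.4) becomes $k(\lambda_0)=K(m,p)+O(N^{-1/2})$.

Two members in the same box therefore satisfy $|K(m,p)-K(m',p')|\le CT/\sqrt N$. Solving for $p'$ gives

$$\big|p'-m'f(m/m',p/m')\big|<\varepsilon:=C'T/\sqrt N,\qquad f=g^{-1}\circ K.$$

By (4.1), $\varepsilon<1/2$ for large $N$, so $p'$ is determined by $m,p,m'$. The surface defined by $f$ is curved, since

$$\det\nabla^2f=(g^{-1})'(K)\,(g^{-1})''(K)\,\frac{K^2g''(x_2/x_1)}{x_1^3}\ne0.$$

At the point $(x_1,x_2)=(m/m',p/m')$, both $x_2/x_1$ and $K$ are confined to fixed intervals of length $Cu$. The point thus lies in a region of area at most $Cu^2$. Choose a weight $w\ge1$ on this region with $\int w\le Cu^2$. By (c), and by (H) with $Q=C\sqrt N$,

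$$\sum_jn_i(j)^2\le Cu^2TN+O\!\left(Ne^{C_u\sqrt{\ln N}}\right).$$

The lower bound in (4.1) makes the second term negligible, which proves (4.5).

*Step 3: packs that overtake each other.* Call box $j$ *rich* for $i$ if $n_i(j)\ge c_1uT/2$. The family $\mathcal F$ occupies a range of $y$ of length less than $0.2N$, so at most $N/T$ boxes are occupied. By (4.4), the rich boxes contain at least $c_1uN/2$ members of $\mathcal F_i$. The Cauchy–Schwarz inequality and (4.5) show that their number is at least

$$c_2N/T,\qquad c_2=\frac{c_1^2}{4C_1}.$$

This constant does not depend on $\nu$ or $u$. We may therefore now fix $\nu\ge2/c_2$, and then the intervals $U_i$.

Let $Z_i=\{j:\text{box }j+i\text{ is rich for }i\}$. For large $N$, all these sets lie in a common set of at most $N/T$ integers, while $\sum_i\#Z_i\ge2N/T$. Hence $\sum_{i<i'}\#(Z_i\cap Z_{i'})\ge N/T$, and some pair $i<i'$ satisfies

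$$\#(Z_i\cap Z_{i'})\ge\frac{2N}{\nu^2T}. \tag{4.6}$$

Put $n=\lceil c_1uT/2\rceil\le T$. For each $j$ in this intersection, choose a fast pack of $n$ members of $\mathcal F_i$ in box $j+i$, and a slow pack of $n$ members of $\mathcal F_{i'}$ in box $j+i'$.

At $\lambda_0$, every fast member is below every slow member, by at most $\nu T$. By (4.3), at $\lambda_0+\delta/2$ it has gained at least $Nd\delta/4=(\nu+1)T$. It is then ahead of every slow member by at least $T\ge n$.

Apply Lemma 4 with $\sigma=S/10$ and $V=CN$. Each fast member is crowded in $\mathcal F$ on a set of measure at least $n\sigma/(CN)$. The fast packs for different $j$ are disjoint. By (4.6) and Lemma 3,

$$\int_I\#\{\text{consecutive gaps of }\mathcal F\text{ that are}\le2\sigma\}\,d\lambda\ \ge\ \frac12\cdot\frac{2N}{\nu^2T}\cdot\frac{n^2\sigma}{CN}\ \ge\ c_3N\delta S. \tag{4.7}$$

*Step 4: passage to the true spacings.* Put $\eta=N^{-M-4}$. Use Proposition 2 with an exponent so large that every member of $\mathcal F$ is within $\eta$ of a true level in the coordinate $y$.

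By (a) and (b), two given members are within $2\eta$ of each other on a set of parameters of measure at most $4\eta/\sqrt N$. Discard these sets for all pairs. This lowers the integral in (4.7) by at most $CN^{5/2}\eta=o(N\delta S)$.

For each remaining parameter, assign to every member a true level within $\eta$ of it. The assignment is strictly increasing. Each gap counted in (4.7) then gives a true gap of length at most $2\sigma+2\eta$, namely the one immediately above the level assigned to its lower end. These true gaps are distinct.

By Weyl's law and (2.2), their indices lie in $[N,2N)$. In the range of wavenumbers considered, an unfolded spacing is at most four times the corresponding gap in $y$, because $2\cdot1.3^2<4$. Finally, $4(2\sigma+2\eta)\le S$. This proves (4.2) with $c(\lambda_0)=c_3/2$. ∎

The same proof applies to the even states, with a sum in place of the difference defining $u_{\rm o}$.

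### 4.2. Spectra of individual billiards

The intervals in Theorem 1 are so short that different energy scales probe almost independent binary digits of $\lambda$. This allows us to remove the parameter average.

**Theorem 2.** *For almost every nondegenerate $\lambda$, and all $0<S\le1$,*

$$\liminf_{N\to\infty}\ \frac1{\ln N}\sum_{\substack{n\le N\\ S_n(\lambda)\le S}}\frac1n\ \ge\ \frac{c(\lambda)}3\,S. \tag{4.8}$$

*In particular, if the spacings of such a billiard have a limiting distribution $W$, in the ordinary or the logarithmic sense, then $W(S)\ge c(\lambda)S/3$ on $(0,1]$.*

*Proof.* By monotonicity it suffices to treat one rational $S$. We may also restrict $\lambda$ to a compact dyadic interval. Put $\chi(t)=\min\{1,(2-2t)_+\}$ and

$$X_j(\lambda)=2^{-j}\sum_{2^j\le n<2^{j+1}}\chi(S_n/S).$$

Then $W_{2^j}(\lambda,S/2)\le X_j\le W_{2^j}(\lambda,S)$. By (2.2), $X_j$ is Lipschitz with constant $C2^j$, where $C$ may depend on $S$.

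From now on $j$ exceeds a large fixed $j_0$. Let $l_j=\lfloor j-2j^{2/3}\rfloor$, and let $\bar X_j(\lambda)$ be the mean of $X_j$ over the dyadic interval of length $2^{-l_j}$ containing $\lambda$. This interval satisfies (4.1) with $N=2^j$. For each nondegenerate $\lambda$, Theorem 1 therefore gives

$$\bar X_j(\lambda)\ge c(\lambda)S/2\qquad\text{for all large }j. \tag{4.9}$$

Put $\Delta_j=X_j-\bar X_j$, so that $|\Delta_j|\le1$. On each dyadic interval of length $2^{-l_j}$, the function $\Delta_j$ has mean zero. For $i\le j$, the function $\Delta_i$ oscillates there by at most $C2^{i-l_j}$. Hence

$$\Big|\int\Delta_i\Delta_j\,d\lambda\Big|\le C\min\{1,2^{i-l_j}\}.$$

The sum of this bound over $i\le j$ is $O(j^{2/3})$, so

$$\int\Big(\frac1J\sum_{j_0<j<J}\Delta_j\Big)^2d\lambda\le CJ^{-1/3}.$$

The right side is summable when $J$ runs through the fourth powers. Along that sequence $J^{-1}\sum\Delta_j\to0$ almost everywhere. Since the terms are bounded, the same holds along all $J$. Together with (4.9), this gives

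$$\liminf_{J\to\infty}\frac1J\sum_{j<J}W_{2^j}(\lambda,S)\ge\frac{c(\lambda)S}2$$

for almost every nondegenerate $\lambda$.

The block $2^j\le n<2^{j+1}$ contributes at least $W_{2^j}/2$ to the sum in (4.8), and $4\ln2<3$. This proves (4.8). The last statement follows because ordinary convergence implies logarithmic convergence to the same limit. ∎

### 4.3. The Robnik billiard

It remains to verify (2.5) for the family of the experiment.

**Lemma 5.** *For the family (2.1), the curvature is positive and $d(G^3/L)/d\lambda<0$ for all $0<\lambda<1/4$.*

*Proof.* Put $a=2\lambda\in(0,1/2)$. On the unit circle $z=e^{it}$, introduce the angle $\alpha=\arg(a+e^{it})$, and write

$$R=(1-a^2\sin^2\alpha)^{1/2},\qquad x=\frac{a\cos\alpha}{R},\qquad |x|\le a.$$

Then $|w'|=R(1+x)$ and $t=\alpha+\arcsin(a\sin\alpha)$. The tangent has direction $\pi/2+2t-\alpha$. Consequently

$$ds=R(1+x)^2d\alpha,\qquad \kappa\,ds=(1+2x)\,d\alpha,$$

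and $\kappa>0$.

Let $\langle\cdot\rangle$ now denote the mean over $\alpha$. Since $\alpha\to\pi-\alpha$ reverses the sign of $x$,

$$\frac G{2\pi}=\langle R^{1/3}H(x)\rangle,$$

where $H$ is the even part of $H_0(x)=[(1+x)(1+2x)]^{2/3}$. Direct differentiation gives $H_0''(0)=2/3$ and

$$H_0'''(x)=-\frac{8x}{27}\Big(2+\frac1{1+x}\Big)\Big(2+\frac1{1+2x}\Big)\big[(1+x)(1+2x)\big]^{-4/3}.$$

The last three factors have positive Taylor coefficients in powers of $-x$. Hence

$$H=1+\frac{x^2}3-\frac{x^4}9-\dots,$$

and all the remaining coefficients are negative. Thus $(H-1)/x^2$ decreases with $|x|$. Since $H(1/2)=3^{2/3}/2>1$, we obtain, for $|x|<1/2$,

$$H\ge1,\qquad xH'\le\tfrac23x^2-\tfrac49x^4. \tag{4.10}$$

For the perimeter, Parseval's identity applied to $(1+az)^{1/2}$ gives

$$\frac L{2\pi}=\sum_{j\ge0}\binom{1/2}{j}^2a^{2j}=1+\frac{a^2}4+\frac{a^4}{64}+\dots\le1+0.256\,a^2.$$

With $\mu=\partial_aL/L$, it follows that

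$$\frac\mu a\ge\Big(\frac12+\frac{a^2}{16}\Big)(1-0.256\,a^2)\ge\frac12-0.07\,a^2. \tag{4.11}$$

Now use $\partial_aR=-a\sin^2\alpha/R$, $\partial_ax=x/(aR^2)$, the bounds (4.10), and $R\le1$. They give

$$\frac{3\,\partial_aG-\mu G}{2\pi a}\le\Big\langle\frac{2\cos^2\alpha}{R^4}\Big\rangle-\frac43a^2\langle\cos^4\alpha\rangle-\Big\langle\frac{\sin^2\alpha}{R^{5/3}}\Big\rangle-\frac\mu a\langle R^{1/3}\rangle.$$

For $a^2\le1/4$, the four means are estimated as follows:

- The first equals $(1-a^2)^{-1/2}$, which is at most $1+0.62\,a^2$ by convexity.
- The second equals $3/8$.
- The third is at least $\frac12+\frac5{16}a^2$, because $R^{-5/3}\ge1+\frac56a^2\sin^2\alpha$.
- The fourth is at least $1-a^2/10$, because $R^{1/3}\ge1-\frac15a^2\sin^2\alpha$ by concavity.

With (4.11), the constant terms cancel and

$$\frac{3\,\partial_aG-\mu G}{2\pi a}\le(0.62-0.5-0.3125+0.12)\,a^2<0.$$

The left side has the sign of $\partial_a(G^3/L)$. ∎

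**Corollary.** *For the Robnik billiard, (4.2) holds at every $\lambda_0\in(0,1/4)$, in particular at $\lambda_0=0.15$. For almost every $\lambda\in(0,1/4)$, (4.8) holds, and the odd spacings cannot converge to a Brody law with $\beta>0$, to the GOE law, or to any other law with level repulsion.*

Theorem 1 also restricts Brody laws whose exponent varies with energy. Suppose that the average in (4.2) is at most $C_0S^{1+\beta_N}$ at $S=N^{-M}$. Then

$$\beta_N\le\frac{\ln(C_0/c(\lambda_0))}{M\ln N}.$$

A Brody law that is accurate within a fixed factor on all polynomially small scales must therefore have $\beta_N=o(1/\ln N)$. This is compatible with the tunneling prediction of [11].

## 5. Conclusion

The Brody-like statistics measured in [5] cannot persist in the semiclassical limit, in the precise senses of Theorems 1 and 2. The cumulative spacing distribution of the odd states is bounded below by a linear function, as the Berry–Robnik picture requires. After the short parameter average, any residual repulsion is confined to spacings smaller than every power of $1/N$. The proof uses only the whispering gallery region and makes no assumption about the ergodicity, localization or statistics of the other states.

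We have not proved the Berry–Robnik formula itself. Our constant is not identified with its value $1-\rho_2^2$, and we give no estimate of the energy at which the bound sets in. Theorem 2 also leaves a null set of shapes undecided, so at the exact value $\lambda=0.15$ we have only the averaged bound (4.2). Determining the constant and removing this last average remain open.
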